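\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\newcommand{\Eq}[1]{(\ref{#1})}
\newcommand{\Th}[1]{Th.~\ref{#1}}
\newcommand{\Lm}[1]{Lemma~\ref{#1}}
\newcommand{\Sec}[1]{\S\ref{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}

\newtheorem{tm}{Theorem}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{cor}[tm]{Corollary}

\title{Arbitrary constant-Jacobian dynamics in three-parameter unfoldings
of a saddle-focus homoclinic tangency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
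\maketitle

\begin{abstract}
Let a three-dimensional diffeomorphism have a quadratic homoclinic tangency to a
saddle-focus whose Jacobian has modulus one. Gonchenko, Meiss and Ovsyannikov
found that the first return maps of a three-parameter unfolding approximate the
three-dimensional H\'enon map, and so have Lorenz-type attractors. We prove that
in every such $C^\infty$ unfolding, with no further genericity assumption, the
higher return maps approximate \emph{every} diffeomorphism of $\R^3$ with constant
positive Jacobian. In particular, the unfolding contains maps with uniformly
hyperbolic strange attractors, for either type of saddle-focus. The same is true
of an explicit four-parameter family of quadratic automorphisms. The proof shows
that a family of rescaling limits can have more parameters than the family from
which it came, and then repeats this gain indefinitely.
\end{abstract}

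\section{Introduction}\label{sec:intro}

Our subject is the bifurcation that gives rise to the 3D H\'enon map
\begin{equation}\label{eq:H}
  \bar x=y,\quad \bar y=z,\quad \bar z=M_1+Bx+M_2y-z^2 .
\end{equation}
Gonchenko, Meiss and Ovsyannikov \cite{GMO} considered a three-parameter unfolding
$g_\eps$ of a quadratic homoclinic tangency to a saddle-focus with Jacobian
$\pm1$. They obtained \Eq{eq:H} as the limit of rescaled first return maps and
deduced that $g_\eps$ has Lorenz-type attractors in parameter domains
accumulating at $\eps=0$. We ask what the same family produces when orbits may
go around the homoclinic loop many times. We will show that the family
\begin{enumerate}
\item has return maps that approximate any prescribed diffeomorphism with constant
      positive Jacobian;
\item therefore has uniformly hyperbolic strange attractors and repellers, as well
      as those of Lorenz type;
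\item shares these properties with the quadratic family obtained by adding one
      term to \Eq{eq:H}.
\end{enumerate}

The results of \cite{GMO} have been extended mainly by enlarging the list of
bifurcations that lead to \Eq{eq:H}. This list now includes heteroclinic cycles
\cite{GST09}, non-simple tangencies \cite{GOT} and resonant saddles \cite{GO};
see \cite{O} for a unified account. The conclusion in each case is the birth of
a discrete Lorenz attractor, whose presence in \Eq{eq:H} rests on
\cite{GOST},\cite{TS},\cite{CTZ}. When the saddle-focus has a two-dimensional
unstable manifold, the limit is the inverse of \Eq{eq:H}. For this case
\cite{GMO} gave a heuristic argument for Lorenz attractors, and Ovsyannikov
\cite{O} later found them by a numerical study of orbits of period six.

A second line of work concerns \emph{universal} maps, whose iterates approximate
all dynamics of a given class. These are locally generic among three-dimensional
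$C^1$ diffeomorphisms \cite{BD}, and are generic in Newhouse domains of
area-preserving maps \cite{GTS07} and in the absolute Newhouse domain of surface
diffeomorphisms \cite{T15}. Mints and Turaev \cite{MT} recently obtained generic
one- and two-dimensional universality in multidimensional Newhouse domains. These
theorems use perturbations drawn from an infinite-dimensional space, so they do
not tell us what occurs in a given finite-parameter family. Here the family is
fixed in advance, and only its three parameters may be changed.

The idea of the proof is a count of parameters. A return map along a cycle of $N$
tangencies between saddle-foci has a nondegenerate limit once $2N$ quantities are
tuned with exponential accuracy. The limit is a composition of $N$ maps
\Eq{eq:H}, and so has $3N$ coefficients. The other $N$ coefficients are
determined by the integer passage times, and they can be made dense. After taking
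the closure they become continuous parameters, which can be spent on a longer
cycle. Since two tangencies already require four parameters, a separate rescaling
is needed to start. The number of parameters then grows as
$3\to4\to6\to9\to12\to\cdots$.

Several tools are borrowed. Our first rescaling lemma is a cyclic version of those
in \cite{GMO},\cite{GST09}. The creation of new tangencies by varying moduli is due
to Gonchenko, Turaev and Shilnikov \cite{GTS93},\cite{GTS07}. We compute in an
anti-integrable limit \cite{AA}, which for three-dimensional quadratic maps was
studied by Hampton and Meiss \cite{HM}. Renormalized iterates, and the
approximation of general maps by compositions of H\'enon-like ones, come from
Turaev \cite{T03},\cite{T15}.

\section{Statement of Results}\label{sec:statement}

Let $g_\eps$, $\eps\in\R^3$, be a $C^\infty$ family of diffeomorphisms of $\R^3$
such that
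\begin{enumerate}
\renewcommand{\labelenumi}{(\Alph{enumi})}
\item $g_0$ has a fixed point $O$ with multipliers
      $(\lambda e^{i\vphi},\lambda e^{-i\vphi},\gamma)$, where $0<\lambda\ne1$
      and $0<\vphi<\pi$;
\item the Jacobian $J=\lambda^2\gamma$ satisfies $|J|=1$ at $\eps=0$;
\item $W^u(O)$ and $W^s(O)$ have a quadratic tangency at $\eps=0$;
\item the splitting $\mu$ of this tangency, the angle $\vphi$ and the Jacobian $J$
      have independent differentials at $\eps=0$.
\end{enumerate}
Apart from the smoothness, these are the hypotheses of \cite{GMO}. The point $O$
has type $(2,1)$ if $\lambda<1$ and type $(1,2)$ if $\lambda>1$.

\begin{tm}\label{tm:1}
Assume (A)--(D). Let $H$ be a $C^\infty$ diffeomorphism of $\R^3$ with constant
positive Jacobian, $\mathbb B$ a closed ball, $r\ge1$ an integer and $\delta>0$.
Then every neighborhood of $\eps=0$ contains an open domain $\Delta$ such that,
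for some $n\ge1$ and some $C^\infty$ diffeomorphism $h$ of $\R^3$,
\[
  \|h^{-1}\circ g_\eps^n\circ h-H\|_{C^r(\mathbb B)}<\delta
  \qquad\text{for all }\eps\in\Delta .
\]
\end{tm}

Denote by $\cQ$ the family of quadratic automorphisms
\begin{equation}\label{eq:Q}
  \bar x=y,\quad \bar y=z,\quad \bar z=M_1+Bx+M_2y+M_3y^2-z^2,\qquad B>0 .
\end{equation}
These maps have the normal form of \cite{LM},\cite{GMO}.

\begin{tm}\label{tm:2}
For any $H$, $\mathbb B$, $r$ and $\delta$ as above, the approximation of \Th{tm:1}
holds for the maps \Eq{eq:Q} on an open set of parameters $(M_1,M_2,M_3,B)$.
\end{tm}

Thus any property of a constant-Jacobian map on a compact set that survives small
perturbations and coordinate changes is found in iterates of both families. Here
are two examples.

\begin{cor}\label{cor}
Under (A)--(D), for either type of $O$ and either orientation of $g_0$, every
neighborhood of $\eps=0$ contains open domains where an iterate of $g_\eps$ has
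(a) any prescribed finite number of hyperbolic Plykin attractors, or (b) a discrete
Lorenz attractor. The same holds for repellers. Such domains also exist in $\cQ$.
\end{cor}

\begin{proof}
Let $\Phi$ be an orientation-preserving diffeomorphism of the plane with the required
Plykin attractors, and put $H(x,y,z)=(\Phi(x,y),\,Bz/\det D\Phi(x,y))$. Its Jacobian
is $B$. For small $B>0$ it has the same hyperbolic attractors in the plane $z=0$,
and these are structurally stable. For (b), let $H$ be a map \Eq{eq:H} with a
discrete Lorenz attractor, which is robust \cite{GOST},\cite{TS},\cite{CTZ}. For
repellers use $H^{-1}$.
\end{proof}

We fix $r$ from now on. For a set $\cG$ of diffeomorphisms of $\R^3$, let
$\cR(\cG)$ be the set of $C^\infty$ diffeomorphisms that are limits, in $C^r$ on
compact sets, of maps $h^{-1}g^nh$ with $g\in\cG$ and $n\ge1$. This set is closed.
Since composition and inversion are continuous,
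\begin{equation}\label{eq:idem}
  \cR(\cR(\cG))=\cR(\cG),\qquad \cR(\cG^{-1})=\cR(\cG)^{-1}.
\end{equation}
A $C^r$ embedding of a closed ball can be approximated by a global $C^\infty$
diffeomorphism. Hence it suffices to check convergence in local $C^r$ charts whose
rescaled domains exhaust $\R^3$.

Let $\cH_N$ be the family of orientation-preserving compositions of $N$ maps
\Eq{eq:H}. Equivalently, these are the period maps of the recurrences
\begin{equation}\label{eq:HN}
  z_{n+1}=M_n+\alpha_nz_{n-1}+\beta_nz_{n-2}-z_n^2,\qquad \beta_1\cdots\beta_N>0,
\end{equation}
with $N$-periodic coefficients. Let $\cQ_0$ consist of the maps in $\cQ$ that have
a fixed point and $M_3\ne0$. The gain of parameters is expressed as follows.

\begin{tm}\label{tm:gain}
(i) If (A)--(D) hold with $\lambda<1$, then
$\cR(\{g_\eps:|\eps|<\eps_0\})\supset\cQ_0$ for every $\eps_0>0$.

(ii) $\cR(\cQ_0)\supset\cH_2$, and $\cR(\cH_N)\supset\cH_{N+1}$ for every $N\ge2$.
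\end{tm}

The return maps are computed in \Sec{sec:local}--\Sec{sec:rescaling}. Part (i) is
proved in \Sec{sec:four} and part (ii) in \Sec{sec:foci}--\Sec{sec:induction}.
Theorems \ref{tm:1} and \ref{tm:2} are deduced in \Sec{sec:density}.

\section{Local and global maps}\label{sec:local}

In this section and the next, we work in any $C^\infty$ family with a
finite-dimensional parameter $t$. A \emph{saddle-focus} is a periodic point of type
$(2,1)$ with nonreal stable multipliers, and $\lambda,\vphi,\gamma,J$ refer to its
period map. We assume that $|J|=1$ at the base value of $t$.

We use the theorem on finitely smooth normal forms \cite{IY}: a $C^\infty$ family
of hyperbolic germs is conjugate, with any prescribed finite smoothness in
coordinates and parameters, to a polynomial family whose nonlinear terms are
resonant at the base parameter. We take the smoothness to be $r+5$. Comparing the
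moduli of the multipliers shows that the local map has the form
\begin{equation}\label{eq:nf}
  \bar x=\lambda R_\vphi x+\sum_{j\ge1}p_j(x)y^j,\qquad
  \bar y=\gamma y+\sum_{j\ge1}q_j(x)y^{j+1}.
\end{equation}
Here $x\in\R^2$, $R_\vphi$ is the rotation by $\vphi$, the sums are finite, and
$p_j$, $q_j$ are homogeneous of degrees $2j+1$, $2j$.

Estimates for a passage of length $k$ will be used only at parameter values where
$k\log|J|$ is bounded, so that $|\gamma|^{-k}\asymp\lambda^{2k}$. We write
$\tO(\delta)$ for a quantity that is bounded by $\delta$ times a fixed power of $k$.

\begin{lm}\label{lm:cross}
The $k$th iterate $(x_0,y_0)\mapsto(x_k,y_k)$ of \Eq{eq:nf} is given by
\begin{equation}\label{eq:cross}
  x_k=\lambda^k(R_{k\vphi}x_0+\rho),\qquad y_0=\gamma^{-k}(y_k+\rho'),
\end{equation}
where $\rho$, $\rho'$ and their derivatives with respect to $(x_0,y_k,t)$ are
$\tO(\lambda^{2k})$.
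\end{lm}

\begin{proof}
Put $x_i=\lambda^iR_{i\vphi}X_i$ and $y_i=\gamma^{i-k}Y_i$. The $j$th term of each
sum acquires the factor $(J^i\gamma^{-k})^j$. So $X_{i+1}-X_i$ and $Y_{i+1}-Y_i$ are
polynomials in $(X_i,Y_i)$ with coefficients $\cO(\lambda^{2k})$, and each
$t$-derivative costs a factor $\cO(k)$. Sum the first increments from $0$ and the
second from $k$. This gives a fixed point problem with contraction constant
$\cO(k\lambda^{2k})$, and the estimates follow by differentiating it.
\end{proof}

Suppose that $W^u(P)$ and $W^s(P')$ have a quadratic tangency, where $P$ and $P'$
are saddle-foci, possibly equal. Write the global map along this orbit, in the
charts \Eq{eq:nf}, as $T(x,y)=(F(x,y),G(x,y))$. Let $y^-(t)$ be the critical point of
$G(0,\cdot)$, and evaluate at $(0,y^-)$
\[
  \mu=G,\quad x^+=F,\quad A=F_x,\quad b=F_y,\quad c=G_x,\quad d=\tfrac12G_{yy}.
\]
We call $\mu$ the splitting function. We have $d\ne0$, $x^+\ne0$ and
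\begin{equation}\label{eq:det}
  \det\begin{pmatrix}A&b\\c&0\end{pmatrix}\ne0 .
\end{equation}
In particular, the vector $b$ and the covector $c$ are nonzero.

\begin{lm}\label{lm:sheets}
Let $Q$ and $Q'$ be saddle-foci. Suppose that $W^u(Q)$ crosses $W^s_{loc}(P)$
transversally at $(X,0)\ne0$, and that $W^s(Q')$ crosses $W^u_{loc}(P')$ transversally
at $(0,Y)\neq0$. For large $m$ and $j$, the manifolds $W^u(Q)$ and $W^s(Q')$ have a
quadratic tangency at the zeros of a splitting function
\begin{equation}\label{eq:sheets}
  \mu'=\mu+\lambda^m\big[C\cos(m\vphi+\vartheta)+o(1)\big]-(\gamma')^{-j}\big[Y+o(1)\big].
\end{equation}
Here $\lambda,\vphi$ belong to $P$ and $\gamma'$ to $P'$. The functions $C>0$ and
$\vartheta$ depend only on $t$, and the terms $o(1)$ are small with their first
$t$-derivatives. If the last term is omitted, the statement holds with $W^s(P')$ in
place of $W^s(Q')$.
\end{lm}

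\begin{proof}
By \Eq{eq:cross}, the $m$th image of the arc of $W^u(Q)$ through $(X,0)$ contains a
graph $x=\lambda^m(R_{m\vphi}X+\tO(\lambda^{2m}))$ over a neighborhood of $y^-$.
Likewise $W^s(Q')$ contains a graph $y=(\gamma')^{-j}(Y+\tO((\lambda')^j))$ over a
neighborhood of $x^+$. These bounds hold with derivatives. The height of the
$T$-image of the first graph above the second is a $C^2$-small perturbation of
$G(0,y)$. Its nondegenerate critical value is \Eq{eq:sheets}, with
$cR_{m\vphi}X=C\cos(m\vphi+\vartheta)$.
\end{proof}

\begin{lm}\label{lm:secondary}
Let $P$ have a quadratic homoclinic tangency at $t_0$, and let a curve in $\{|J|=1\}$
cross $\{\mu=0\}$ transversally at $t_0$. Then the curve contains points $t_k\to t_0$
at which $P$ has another quadratic homoclinic tangency, and at which $\mu$ and $d$
have opposite signs. The differentials of the new splitting functions tend to
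$\dd\mu(t_0)$.
\end{lm}

\begin{proof}
Put $\mu=\lambda^k\xi$, where $\xi/d$ lies in a compact interval of negative numbers.
One branch of the curve $T(0,y)$ reaches a height $y_0=\cO(\lambda^{2k})$ at a value
of $y-y^-$ which, by the Morse lemma, is a smooth function of
$\lambda^{k/2}\sqrt{(\lambda^{-k}y_0-\xi)/d}$. By \Eq{eq:cross}, the $k$th image of this
branch contains a graph $x=\lambda^k(R_{k\vphi}x^++\tO(\lambda^{k/2}))$ over a
neighborhood of $y^-$. The bound holds with derivatives in $y$, $\xi$ and the other
parameters. As in \Lm{lm:sheets}, we get the splitting function
\[
  \mu'=\lambda^k\big[\xi+C\cos(k\vphi+\vartheta)+o(1)\big].
\]
Since $0<\vphi<\pi$, for infinitely many $k$ the cosine at $t_0$ has the sign of $d$
and modulus at least $1/3$. For such $k$ we solve $\mu'=0$ for $\xi$. The formula also
gives $\dd\mu'\to\dd\mu$.
\end{proof}

Note that at $t_k$ the original tangency has split into two transverse homoclinic
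orbits.

\section{Rescaled return maps}\label{sec:rescaling}

Consider saddle-foci $P_n$, $n\in\Z/N\Z$, with quadratic tangencies between
$W^u(P_n)$ and $W^s(P_{n+1})$. Denote the global maps by $T_n=(F_n,G_n)$, the splitting
functions by $\mu_n$, and the coefficients by $A_n^0,b_n^0,c_n^0,d_n^0$. We follow orbits
that spend $k_n$ periods near $P_n$, where all $k_n$ are large and comparable. Put
\[
  \Lambda_n=\lambda_n^{k_n},\qquad \Gamma_n=\gamma_n^{k_n},\qquad R_n=R_{k_n\vphi_n}.
\]
On the $n$th passage we use the coordinates $(p,y)=(x_0,y_{k_n})$ of \Eq{eq:cross}.
The step to the next passage is then
\begin{equation}\label{eq:step}
  \bar p=F_n(\Lambda_n(R_np+\rho),y),\qquad
  \bar y+\rho'(\bar p,\bar y)=\Gamma_{n+1}G_n(\Lambda_n(R_np+\rho),y).
\end{equation}
Choose reference points $(p_n,y_n)$ that satisfy the first equation exactly, and let
$m_n$ be the right side minus the left side of the second. For the deviations
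$(\pi,\eta)$ from these points, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\begin{split}
  \bar\pi&=b_n\eta+b_n'\eta^2+\Lambda_nA_n\pi+E,\\
  \bar\eta&=m_n+\Gamma_{n+1}\big(\nu_n\eta+d_n\eta^2+\Lambda_nc_n\pi+E\big)
           +\tO\big(\Lambda_{n+1}^2(|\bar\pi|+|\bar\eta|)\big),
\end{split}
\end{equation}
where each $E$ is $\tO(|\eta|^3+\Lambda_n|\pi||\eta|+\Lambda_n^2|\pi|^2)$. The displayed
coefficients are the exact Taylor coefficients of the right sides of \Eq{eq:step}.
Since the error terms are Taylor remainders, the bounds that we obtain for them after
rescaling also hold for $r$ derivatives in the rescaled variables.

\begin{lm}\label{lm:ref}
Let $I\subset\Z/N\Z$. Suppose that all the $\mu_n$, together with the $\vphi_n$ for
$n\in I$, are coordinates on the parameter space. Let $\hat t$ be a point near the base
value at which the $k_n\log|J_n|$ are bounded and
\begin{equation}\label{eq:match}
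  \mu_n=0\ \text{ for all }n,\qquad c_n^0R_nb_{n-1}^0=0\ \text{ for }n\in I .
\end{equation}
Then the reference points and $t$ can be chosen so that $m_n/\Gamma_{n+1}$, $\nu_n$ and,
for $n\in I$, $c_nb_{n-1}$ equal any given functions of these unknowns that are
exponentially small in $C^1$. Up to exponentially small errors, $t=\hat t$, $b_n=b_n^0$,
$d_n=d_n^0$, $A_n=A_n^0R_n$ and $c_n=c_n^0R_n$.
\end{lm}

\begin{proof}
Without the exponentially small terms, the system to be solved is
\[
  \partial_yG_n(0,y_n)=0,\quad G_n(0,y_n)=0,\quad
  \partial_xG_n(0,y_n)R_n\partial_yF_{n-1}(0,y_{n-1})=0,\quad p_{n+1}=F_n(0,y_n),
\]
with the third equation only for $n\in I$. It has a solution with $t=\hat t$ and
$y_n=y_n^-$. In the unknowns $y_n-y_n^-$, $\mu_n$, $\vphi_n$, $p_n$ its Jacobian matrix is
block triangular. The third diagonal block is
$\mathrm{diag}(\pm k_n|c_n^0||b_{n-1}^0|)+\cO(1)$, so the inverse matrix is bounded. The
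second derivatives are $\tO(1)$. The implicit function theorem therefore allows the
exponentially small terms to be restored.
\end{proof}

In the next two lemmas we take a sequence of passage times tending to infinity, and
solutions $\hat t$ of \Eq{eq:match} tending to the base value. We assume that $R_n$ and
$J_n^{k_n}$ converge, the latter to nonzero limits. We write $\cR$ for the set of limits
of the family under consideration.

\begin{lm}[First Rescaling Lemma]\label{lm:resc1}
Let $N\ge2$ and $I=\Z/N\Z$, and let the family preserve orientation. Suppose that
$\log\Gamma_n-K$ converges for each $n$, where $K\to\infty$. Define $j_n$ and the
$N$-periodic sequence $\sigma_n$ by
\[
  j_n=\lim k_n\log J_n,\qquad \sigma_n-2\sigma_{n-1}=\lim(\log\Gamma_n-K).
\]
Then $\cR$ contains \Eq{eq:HN} for all $M_n,\alpha_n$, and for certain $\beta_n$ with
\begin{equation}\label{eq:beta}
  \log|\beta_n|=2\sigma_{n-2}+\tfrac12\sigma_{n-1}-\tfrac52\sigma_n
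  +\tfrac12(j_{n-1}+j_n)+C_n .
\end{equation}
The constants $C_n$ depend only on the global maps at the base value. The signs of the
$\beta_n$ depend only on these maps and on the limits of the $R_n$. Replacing $\lim R_n$
by its negative reverses the signs of $\beta_n$ and $\beta_{n+1}$.
\end{lm}

\begin{proof}
Put $\delta=e^{-K/2}$, so that $\Lambda_n\asymp\delta$ and $\Gamma_n\asymp\delta^{-2}$. The
equations $\ell_{n+1}=-\Gamma_{n+1}d_n\ell_n^2$ have a unique nonzero periodic solution,
because they fix the signs and are linear in $\log|\ell_n|$. We have
$|\ell_n|\asymp\delta^2$. By \Lm{lm:ref} we can arrange that
\[
  m_n=M_n\ell_{n+1},\qquad \nu_n=0,\qquad
  c_nb_{n-1}=\frac{\alpha_n\ell_{n+1}}{\Gamma_{n+1}\Lambda_n\ell_{n-1}}=\cO(\delta).
\]
On the $n$th passage introduce the coordinates
\[
  Y=\frac{\langle b_{n-1},\pi\rangle}{|b_{n-1}|^2\ell_{n-1}},\qquad
  Z=\frac{\eta}{\ell_n},\qquad
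  W=\frac{\Gamma_{n+1}\Lambda_n}{\ell_{n+1}}\,c_n\pi .
\]
When these are bounded, $\pi=\ell_{n-1}b_{n-1}Y+\cO(\delta^3)$ and $E=\tO(\delta^5)$. Up to
terms $\tO(\delta)$, \Eq{eq:taylor} becomes
\[
  \bar Y=Z,\qquad \bar Z=M_n+W-Z^2,\qquad \bar W=\alpha_{n+1}Z+\beta_{n+1}Y,
\]
where
\begin{equation}\label{eq:beta0}
  \beta_{n+1}=\Gamma_{n+2}\Lambda_{n+1}\Lambda_n\frac{\ell_{n-1}}{\ell_{n+2}}\;
  c_{n+1}A_nb_{n-1}.
\end{equation}
The last factor has the same limit as $c_{n+1}^0R_{n+1}A_n^0R_nb_{n-1}^0$, and this limit
is nonzero. Indeed, by \Eq{eq:match} the vector $v=R_nb_{n-1}^0$ spans $\ker c_n^0$. By
\Eq{eq:det}, $A_n^0v$ is then independent of $b_n^0$, which spans the kernel of
$c_{n+1}^0R_{n+1}$.

The substitution $(Y,Z,W)=(z_{n-1},\,z_n,\,\alpha_nz_{n-1}+\beta_nz_{n-2})$ turns the limit
into \Eq{eq:HN}. The statement on signs follows from \Eq{eq:beta0}. To obtain
\Eq{eq:beta}, insert in \Eq{eq:beta0} the relations
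$2\log\Lambda_n=k_n\log J_n-\log\Gamma_n$ and
$\log\Gamma_n=\log|\ell_n|-2\log|\ell_{n-1}|-\log|d_{n-1}|$.
\end{proof}

For $N=2$ this lemma uses four parameters. If there are only three, one angle has to be
left unmatched. A nondegenerate limit still exists when the passage times are in the
ratio $2:3$.

\begin{lm}[Second Rescaling Lemma]\label{lm:resc2}
Let $N=2$, $P_1=P_2$ and $I=\{1\}$. Take $k_1=2k$ and $k_2=3k+i$, with $i$ fixed and
$k\to\infty$. Suppose that
\[
  B=\det DT_1\,\det DT_2\,\lim J^{k_1+k_2}>0,
\]
where the determinants are taken at the tangency points. There are two angles modulo
$\pi$, independent of $i$, such that if the angle of $\lim R_2$ differs from both, then
$\cR$ contains every map in $\cQ_0$ with Jacobian $B$.
\end{lm}

\begin{proof}
Put $\delta=\lambda^{k/2}$. Absorbing factors with finite nonzero limits into the
coefficients of \Eq{eq:taylor}, we may take
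\[
  \Lambda_1=\delta^4,\qquad\Lambda_2=\delta^6,\qquad
  \Gamma_1=\delta^{-8},\qquad\Gamma_2=\delta^{-12}.
\]
Fix real numbers $l$, $l'$ and $U\ne0$. By \Lm{lm:ref} we can arrange that $m_1=m_2=0$ and
\[
  \nu_1=\delta^{10}U,\qquad \nu_2=\delta^8V,\qquad c_1b_2=\delta^8\theta,
\]
where $V$ and $\theta$ are defined by
\begin{equation}\label{eq:cancel}
  UV+c_2b_1=\delta^2l,\qquad U\theta+c_1A_2b_1=\delta^2l'.
\end{equation}
Let $e'=c_1^T/|c_1|^2$ and $e=b_2-\delta^8\theta e'$, so that $c_1e'=1$ and $c_1e=0$. On the
first passage put
\[
  \pi=\delta^{10}Ye+\delta^{20}Xe',\qquad \eta=\delta^{12}Z,\qquad W=X+d_1Z^2 .
\]
In the first step $E=\tO(\delta^{26})$. The deviations on the second passage are therefore
\[
  \pi_2=\delta^{12}b_1Z+\delta^{14}A_1eY+\tO(\delta^{24}),\qquad
  \eta_2=\delta^{10}UZ+\delta^{12}W+\tO(\delta^{14}).
\]
In the second step $E=\tO(\delta^{28})$, so that
\[
\begin{split}
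  \bar\pi&=b_2\eta_2+b_2'\eta_2^2+\delta^6A_2\pi_2+\tO(\delta^{28}),\\
  \bar\eta&=V\eta_2+\delta^{-8}d_2\eta_2^2+\delta^{-2}c_2\pi_2+\tO(\delta^{18}).
\end{split}
\]
Now $\bar Z=\delta^{-12}\bar\eta$ and $\bar X=\delta^{-20}c_1\bar\pi$. In each of them the terms
of order $\delta^{-2}$ combine to a bounded one by \Eq{eq:cancel}. Up to terms
$\tO(\delta^2)$, the return map is
\begin{equation}\label{eq:lim2}
  \bar Y=UZ,\qquad
  \bar Z=lZ+\sigma Y+VW+d_2U^2Z^2,\qquad
  \bar X=l'Z+\tau Y+\theta W+\kappa U^2Z^2,
\end{equation}
where $\sigma=c_2A_1e$, $\tau=c_1A_2A_1e$ and $\kappa=c_1b_2'$.

Pass to the limit in the coefficients. Eliminating $X$ and $Y$, we find that the successive
values of $Z$ satisfy
\begin{equation}\label{eq:rec2}
  z_{n+1}=(l+\theta)z_n+(Vl'-\theta l+\sigma U)z_{n-1}+U(V\tau-\theta\sigma)z_{n-2}
  +qz_n^2+q'z_{n-1}^2,
\end{equation}
with $q=Vd_1+d_2U^2$ and $q'=U^2(V\kappa-\theta d_2)$. The coefficient of $z_{n-2}$ is the
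Jacobian of \Eq{eq:lim2} at the origin. It equals $B$, since by \Eq{eq:cross} a passage of
length $k$ has Jacobian $J^k(1+o(1))$. If $V\ne0$, then $B\neq0$ implies that the change
from $(X,Y,Z)$ to $(z_{n-2},z_{n-1},z_n)$ is a polynomial automorphism.

By \Eq{eq:cancel}, $V=-c_2b_1/U$ and $q'=U\omega$, where $\omega=(d_2c_1A_2-\kappa c_2)b_1$.
Since $c_1b_2=0$ in the limit, \Eq{eq:det} shows that the covectors $c_1A_2^0$ and $c_2^0$ are
independent. So each of $c_2b_1$ and $\omega$ is, up to a nonzero factor, a fixed nonzero
covector applied to $R_2b_1^0$. Each vanishes for one angle modulo $\pi$, and these are the
two excluded angles. For any other angle,
\[
  \frac q{q'}=\frac1\omega\Big(d_2U-\frac{d_1\,c_2b_1}{U^2}\Big)
\]
takes every real value as $U$ varies. Once $U$ is chosen, $l$ and $l'$ give arbitrary
values to the coefficients of $z_n$ and $z_{n-1}$. Every map in $\cQ_0$ with Jacobian $B$
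takes the form \Eq{eq:rec2}, with $q'/q=-M_3$, after its fixed point is moved to the origin
and the variables are scaled.
\end{proof}

\section{From three parameters to four: Proof of \Th{tm:gain}(i)}\label{sec:four}

Put $L=\log|J|$ and use $(\mu,\vphi,L)$ as parameters. Choose $\vphi_*$ close to $\vphi(0)$
with $\vphi_*/\pi$ irrational, and apply \Lm{lm:secondary} to the line $\vphi=\vphi_*$, $L=0$.
We obtain a point, as close to $\eps=0$ as we wish, at which $O$ has both a transverse
homoclinic orbit and a quadratic tangency. If $\mu_1$ is the splitting function of this
tangency, then $(\mu_1,\vphi,L)$ are coordinates.

Next apply \Lm{lm:sheets} with all four saddle-foci equal to $O$. Take $j$ even and
$m=2j-2j_0$, where $j_0$ is fixed so that $\chi=\lambda^{2j_0}Y/C$ satisfies $0<|\chi|<1$. On
the surface $\mu_1=0$, the second splitting function $\mu_2$ vanishes when
\[
  \cos(m\vphi+\vartheta)-\chi e^{-jL}+o(1)=0 .
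\]
For $L=0$ this equation has solutions $\vphi_j\to\vphi_*$. There the differential of the left
side is
\[
  j\big[-2\sin(m\vphi_j+\vartheta)\,\dd\vphi+\chi\,\dd L\big]+\cO(1),
\]
and the sine is bounded away from zero. Hence $(\mu_1,\mu_2,\vphi)$ are coordinates. The
curve $\mu_1=\mu_2=0$ crosses $L=0$ with a slope $s_j=\dd L/\dd\vphi$ that is nonzero and
bounded uniformly in $j$.

Fix a large $j$ and take the crossing point as the base value. For $k_1=2k$, the equations
\Eq{eq:match} have solutions on this curve with
\[
  \vphi=\vphi_j+\frac{w+o(1)}{2k},\qquad w\equiv w_0-2k\vphi_j \pmod\pi,
\]
where $w_0$ is a constant and $w$ is bounded. Let $G_j$ be the closure of
$\pi\Z+2\vphi_j\Z$. Every $w\in w_0+G_j$ occurs as a limit along some sequence $k\to\infty$,
and then $|J|^{k_1+k_2}\to\exp(5s_jw/2)$. Pass to a subsequence on which the rotations
converge.

If $g_0$ preserves orientation, then $B>0$ in \Lm{lm:resc2}. Otherwise $J<0$, and we make
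$B>0$ by choosing the parity of $k_2$. The three choices $i$, $i+2$, $i+4$ give different
angles of $\lim R_2$ modulo $\pi$, because $\vphi_j$ is close to $\vphi_*$. So one of them is
admissible.

Consequently $\cR$ contains all maps of $\cQ_0$ for which $\log B$ lies in a certain
translate of $\frac52s_jG_j$. Since $\vphi_*/\pi$ is irrational and the $s_j$ are bounded and
nonzero, the gaps in these sets tend to zero as $j\to\infty$. As $\cR$ is closed, it contains
$\cQ_0$. \qed

\section{Saddle-foci of quadratic maps}\label{sec:foci}

To continue, we need a tangency in the limit family and enough independent moduli.

\begin{lm}\label{lm:foci}
Consider either $\cQ_0$, with $D=4$, or $\cH_N$, with $N\ge2$ and $D=3N$. There is an analytic
family $f_t$, defined near a point $t_0\in\R^D$, whose members are conjugate to maps of this
class. Its Jacobian $B(t)$ equals one at $t_0$. It has a finite set $\cP$ of homoclinically
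related saddle-foci with the following properties, where $\Sigma=\{B=1\}$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item A point $O\in\cP$ has a quadratic homoclinic tangency at $t_0$, and $\dd\mu$, $\dd B$
      are independent.
\item The differentials $\dd\vphi_P$, $P\in\cP$, have rank $D$ at all points of $\Sigma$
      outside a proper analytic subset.
\item If the integers $m_P,n_P$ are not all zero, then
      $\sum_P(2\pi m_P+n_P\vphi_P)/\log\gamma_P$ does not vanish identically on $\Sigma$.
\end{enumerate}
\end{lm}

The rest of this section is the proof, and its notation is independent of
\Sec{sec:rescaling}. Let $f_t$ be the period map of
\begin{equation}\label{eq:AI}
  z_n^2=1+a_nz_{n-1}+M_3z_{n-1}^2+b_nz_{n-2}-e_nz_{n+1},
\end{equation}
with $N$-periodic coefficients. For $\cQ_0$ we take $N=1$, and for $\cH_N$ we take $M_3=0$.
When $b_ne_n\ne0$, a periodic scaling of the $z_n$ gives \Eq{eq:Q} or \Eq{eq:HN}, and
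$B=\prod b_n/e_n$. The linearized equation is
\begin{equation}\label{eq:var}
  2z_nu_n=\tilde a_nu_{n-1}+b_nu_{n-2}-e_nu_{n+1},\qquad \tilde a_n=a_n+2M_3z_{n-1}.
\end{equation}

Let $\mathbb D$ be a small complex polydisc about the origin in the space of coefficients. By
the contraction principle, for coefficients in $\mathbb D$ each sequence of signs $s_n=\pm1$
codes a unique solution with $z_n$ close to $s_n$. This solution is holomorphic in the
coefficients. Let $O$ be the orbit coded by plus signs only. Call a code \emph{short} if it has
just one minus sign, or just two at distance $1$ or $2$. When $N=2$ we exclude the codes with
two minus signs in even positions. Up to shifts by $N$ there are finitely many short codes.

\subsection*{A homoclinic tangency}

First set $b=e=0$, so that $z_n=s_n(1+a_nz_{n-1}+M_3z_{n-1}^2)^{1/2}$. We follow a path with
parameter $v$, starting in $\mathbb D$ at a small $v_0>0$ and ending slightly beyond $v=1$.

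For $\cH_N$, take $a_0=0$, $a_1=v$, and $a_n=v_0$ for the other residues. The radicands are
positive for $v<1$. At $v=1$ a radicand vanishes only just after a minus sign in a position
divisible by $N$, and that radicand equals $1-v$.

For $\cQ_0$, take $M_3=-v/4$ and $a=-2M_3z_*$, where $z_*=(1+M_3)^{-1/2}$. In the variable
$\hat z=z/z_*$ the equation is
\[
  \hat z_n^2=1-\tfrac v4(\hat z_{n-1}-1)^2,
\]
and $O$ is $\hat z=1$. The positive branch attracts $[0,1]$ to $O$. For $v\le1$ a radicand
vanishes only if $v=1$ and $\hat z_{n-1}=-1$. On a homoclinic orbit $\hat z=-1$ occurs only at
the first minus sign, and the next radicand equals $1-v$.

Thus, in both cases, each short code has at most one vanishing radicand, and at least one short
code has one. Moreover $\prod\tilde a_n=0$ on $O$ along the whole path. Regard \Eq{eq:AI} as an
equation for sequences that tend to $O$ as $n\to\pm\infty$. Its linearization is bidiagonal, and
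it is invertible if no $z_n$ vanishes. If $z_m=0$, the equations with $n\ne m$ determine the
other variables smoothly in terms of $z_m$ and the parameters. The remaining equation is
\begin{equation}\label{eq:fold}
  z_m^2=C(v)(1-v),\qquad C(v)>0 .
\end{equation}

Now put $b_n=e_n=-\epsilon$ with $\epsilon>0$ small, so that $B=1$. Along $O$, equation
\Eq{eq:var} has an invariant plane $u_n=\xi_nu_{n-1}+\xi_n'u_{n-2}$, determined through the
implicit function theorem by
\[
  \xi_n=\frac{\tilde a_n-e_n\xi'_{n+1}}{2z_n+e_n\xi_{n+1}},\qquad
  \xi_n'=\frac{b_n}{2z_n+e_n\xi_{n+1}} .
\]
The two multipliers on this plane have product $\prod(-\xi_n')$, which is positive and of order
$\epsilon^N$. Their sum is smooth in all the parameters and equals $\prod\tilde a_n/(2z_n)$ at
$\epsilon=0$. The derivative of this sum with respect to $a_0$ is nonzero on the path; for $\cQ_0$
this is because $\partial\tilde a/\partial a=1+M_3$ there. Hence a small correction of $a_0$,
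smooth in $v$, makes $O$ a saddle-focus whose angle is a fixed irrational multiple of $\pi$ along
the whole path.

For small $\epsilon$, the nondegenerate solutions and the folds \Eq{eq:fold} persist on the
corrected path. If we first solve the equations with large $|n|$, we obtain the local invariant
manifolds of $O$, and what remains is equivalent to the equation $G(0,y)=0$ of \Sec{sec:local}.
So nondegenerate solutions are transverse homoclinic orbits, and the folds are quadratic
tangencies that are split transversally by $v$.

Let $v_*$ be the first value at which a short code folds. Its two homoclinic orbits exist for
$v<v_*$. By \Lm{lm:secondary}, there is a $v_1<v_*$ at which $O$ has another quadratic tangency,
split transversally by $v$. Let $t_0$ be the corresponding point. This proves (a). All the orbits
with short codes are transverse on the entire segment $v_0\le v\le v_1$.

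\subsection*{The set $\cP$}

We take one periodic orbit for each short code. If the code has two minus signs, we repeat that
pair with a long block of plus signs between repetitions. If it has one minus sign, in position
$m$, we do the same with a pair of widely separated minus signs in positions congruent to $m$
modulo $N$. By transversality and the compactness of $[v_0,v_1]$, for all long enough blocks these
orbits are saddles homoclinically related to $O$ along the whole segment. Their unstable
multipliers are positive. Indeed, the sign is constant on the segment, and at $v_0$ it is the sign
of $\prod(z_n/\epsilon)$.

Suppose the last block consists of $k$ periods. By \Lm{lm:cross}, the stable multipliers at $t_0$
are the eigenvalues of $\lambda^k(\mathcal AR_{k\vphi}+o(1))$. Here
$\mathcal A=F_x-F_yG_x/G_y$ is computed from the global map of a fixed transverse homoclinic
orbit. Since $B=1$ and the unstable multiplier is positive, $\det\mathcal A>0$. The trace of
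$\mathcal AR_\theta$ vanishes for some $\theta$, and $\vphi/\pi$ is irrational. So the orbit is a
saddle-focus for infinitely many $k$.

Choose such values of $k$ so that the periods $p_P$ under $f_t$ are all different. Let $\cP$
consist of these orbits and $O$.

\subsection*{Independence of the multipliers}

The orbits in $\cP$ and their multipliers continue analytically, within the complexification of
$\Sigma$, along the segment and then through the connected set
$\{\prod b_n=\prod e_n\ne0\}\cap\mathbb D$. We avoid the proper analytic subsets on which two
stable multipliers coincide. It is therefore enough to check (b) and (c) near one point of this
set.

Write $b_n=\omega_na_na_{n-1}$ and $M_3=\frac12\kappa a$, with $\kappa=0$ for $\cH_N$, and regard
$(a,\omega,e,\kappa)$ as small parameters. We seek solutions of \Eq{eq:var} of the forms
$u_n=\frac12s_na_nw_nu_{n-1}$ and $e_nu_{n+1}=-2s_nw_n'u_n$. With $\zeta_n=s_nz_n$, the resulting
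equations determine $w_n$ and $w_n'$ as holomorphic functions close to $1$, and give
\begin{equation}\label{eq:riccati}
\begin{split}
  w_n\big(\zeta_n+\tfrac14e_na_{n+1}s_ns_{n+1}w_{n+1}\big)
     &=1+s_{n-1}\big(\kappa\zeta_{n-1}+2\omega_n/w_{n-1}\big),\\
  w_n'&=\zeta_n+\tfrac14e_{n-1}a_ns_{n-1}s_n+\cO_3 .
\end{split}
\end{equation}
Here $\cO_j$ denotes holomorphic terms of order at least $j$. Two multipliers of a periodic orbit
are thus $\lambda_1=\prod\frac12s_na_nw_n$ and $\gamma=\prod(-2s_nw_n'/e_n)$. The third,
$\lambda_2$, is fixed by the Jacobian. Put $\Theta_P=\log(\lambda_1/\lambda_2)$, which continues
$\pm2i\vphi_P$. Up to additive constants,
\begin{equation}\label{eq:logs}
  \log\gamma_P=p_P\mathcal L+\sum\log w_n',\qquad
  \Theta_P=p_P\mathcal L'+\sum(2\log w_n+\log w_n'),
\end{equation}
where the sums run over the orbit, $\mathcal L=-\sum_{n=1}^N\log e_n$ and
$\mathcal L'=-\sum_{n=1}^N\log\omega_n$.

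Put $\Delta_n=a_ns_{n-1}-e_ns_{n+1}$. From \Eq{eq:AI} and \Eq{eq:riccati}, up to $\cO_3$ and
terms that do not depend on the signs,
\[
\begin{split}
  \log\zeta_n&=\tfrac12\Delta_n+\tfrac14\big(a_ns_{n-1}\Delta_{n-1}-e_ns_{n+1}\Delta_{n+1}\big)
               +\tfrac12a_ne_ns_{n-1}s_{n+1},\\
  \log w_n&=(\kappa+2\omega_n)s_{n-1}\big(1+\tfrac12\Delta_{n-1}\big)
            -2\omega_n(\kappa+2\omega_{n-1})s_{n-2}s_{n-1}\\
          &\qquad-\log\zeta_n-\tfrac14e_na_{n+1}s_ns_{n+1},\\
  \log w_n'&=\log\zeta_n+\tfrac14e_{n-1}a_ns_{n-1}s_n .
\end{split}
\]
To the same accuracy, the second sum in \Eq{eq:logs} is therefore
$\sum(K_n^0s_n+K_n^1s_{n-1}s_n+K_n^2s_{n-1}s_{n+1})$, where
\[
\begin{split}
  K_n^0&=2\kappa+4\omega_{n+1}-\tfrac12a_{n+1}+\tfrac12e_{n-1},\\
  K_n^1&=\tfrac12\big(a_nK_n^0-e_{n-1}K_{n-1}^0\big)-4\omega_{n+1}(\kappa+2\omega_n)
         -\tfrac14a_ne_{n-1},\\
  K_n^2&=-\tfrac12a_ne_n .
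\end{split}
\]
Let $U_m=-2(K_m^0+K_m^1+K_{m+1}^1+K_{m-1}^2+K_{m+1}^2)$. For the three kinds of orbit in
$\cP\setminus\{O\}$, the function $\Theta_P-p_P\Theta_O$ equals, up to constants and $\cO_3$,
\[
  2U_m,\qquad U_{m-1}+U_m+4K_m^1,\qquad U_{m-1}+U_{m+1}+4K_m^2 .
\]
So the span of the $\dd\Theta_P$ contains the differentials of $K_m^0+\cO_2$, $K_m^1+\cO_3$,
$K_m^2+\cO_3$ and $\Theta_O$. The only exception is that one $K_m^2$ is missing when $N=2$.

Evaluate these differentials at the point
\begin{equation}\label{eq:point}
  a_n=\tau,\qquad \omega_n=\tau^2,\qquad e_n=\tau^4,\qquad \kappa=0,
\end{equation}
where $B=1$. Multiply them by $1$, $\tau^{-1}$, $\tau^{-1}$ and $\tau^2$, respectively. As
$\tau\to0$ they tend to
\[
  \dd K_m^0,\qquad \tfrac12\dd K_m^0-\tfrac14\dd a_m,\qquad -\tfrac12\dd e_m,\qquad
  -\sum\dd\omega_n .
\]
On the common kernel of these forms all $\dd a_m$ vanish. So do all $\dd e_m$, except perhaps one
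when $N=2$. Summing the $\dd K_m^0$ gives $4N\,\dd\kappa+\sum\dd e_m=0$. For $\cQ_0$ this forces
$\dd\kappa=0$, and for $\cH_2$ it forces the remaining $\dd e_m$ to vanish. Then all $\dd\omega_m$
vanish too. The kernel is trivial, and (b) follows.

Now suppose that the function in (c) vanishes identically, and continue it to the point
\Eq{eq:point}. Since $B=\prod\omega_na_n^2/e_n$, the two loops
\[
  (\omega_0,e_0)\mapsto(e^{i\theta}\omega_0,\,e^{i\theta}e_0),\qquad
  (a_0,e_0)\mapsto(e^{i\theta}a_0,\,e^{2i\theta}e_0),\qquad 0\le\theta\le2\pi,
\]
preserve $B$. They leave the sums in \Eq{eq:logs} unchanged, and shift
$(\mathcal L,\mathcal L')$ by $-(2\pi i,2\pi i)$ and $-(4\pi i,0)$. The lattice of these shifts is
Zariski dense. We conclude that
\[
  \sum_P\frac{2\pi m_P\pm n_P(p_P\mathcal L'+C_P')/2i}{p_P\mathcal L+C_P}=0
\]
identically in $\mathcal L$ and $\mathcal L'$, for certain constants $C_P$, $C_P'$. Here
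$\mathrm{Re}\,C_P=\sum\log(2w_n')$. Since $P\ne O$ has two minus signs per period,
\[
  \mathrm{Re}\,C_P/p_P=\mathrm{Re}\,C_O-2\tau/p_P+\cO(\tau^2).
\]
The periods are distinct, so for small $\tau$ the poles in $\mathcal L$ are distinct. Every
numerator therefore vanishes identically, and $n_P=m_P=0$. This proves (c) and \Lm{lm:foci}. \qed

\section{Longer compositions: Proof of \Th{tm:gain}(ii)}\label{sec:induction}

Let $f_t$ be the family of \Lm{lm:foci}. Put $N'=2$ for $\cQ_0$ and $N'=N+1$ for $\cH_N$. In both
cases $2N'\le D$. We show that $\cR(\{f_t\})\supset\cH_{N'}$.

\emph{Choice of the saddle-foci.} The tangency of $O$ can be moved off the zero set of any nonzero
analytic function on $\Sigma$, with arbitrarily small changes of the parameter and of $\dd\mu$.
Indeed, apply \Lm{lm:secondary} to each curve of an analytic foliation of $\Sigma$ transverse to
$\{\mu=0\}$. A function that vanished at all the resulting points would vanish on each curve.

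We may thus assume that the $\dd\vphi_P$ have rank $D$ at $t_0$. Choose a subspace
$\Pi\subset\R^D$ of dimension $2N'$ on which $\dd\mu$ and $\dd B$ are independent. We can then pick
$Q_1,\dots,Q_{N'-1}\in\cP$, with angles $\chi_i$, and $P_1,\dots,P_{N'}\in\cP$, with angles
$\vphi_n$, so that on $\Pi$
\begin{equation}\label{eq:basis}
\begin{split}
  &\dd\mu,\ \dd B,\ \dd\chi_1,\dots,\dd\chi_{N'-1}\quad\text{are independent},\\
  &\dd\mu,\ \dd\chi_1,\dots,\dd\chi_{N'-1},\ \dd\vphi_1,\dots,\dd\vphi_{N'}\quad\text{form a basis}.
\end{split}
\end{equation}

\emph{The passage times.} Let $\mathbb G(t)\subset\R^{2N'}$ be the closure of the group of vectors
with components
\begin{equation}\label{eq:group}
  \big(k_n\log\gamma_n-K,\ \ 2\pi i_n-k_n\vphi_n\big),\qquad k_n,i_n\in\Z,\quad K\in\R,
\end{equation}
where $\gamma_n$ belongs to $P_n$. The vectors with $K=0$ form a lattice, and $K$ generates a linear
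flow on the quotient torus. Hence every element of $\mathbb G(t)$ is a limit of vectors
\Eq{eq:group} with $K\to+\infty$.

Fix $\epsilon>0$. We use the quantitative form of Kronecker's theorem: there is a constant
$C(\epsilon,N')$ such that a closed subgroup is $\epsilon$-dense unless a nontrivial character with
frequency of norm at most $C(\epsilon,N')$ is trivial on it. (This follows from Poisson summation
for a bump function supported in an $\epsilon$-ball.) A character with frequency $(\xi_n,l_n)$ is
trivial on $\mathbb G(t)$ exactly when
\[
  l_n\in\Z,\qquad \xi_n=\frac{2\pi m_n+l_n\vphi_n}{\log\gamma_n}\ \text{ with }m_n\in\Z,\qquad
  \sum\xi_n=0 .
\]
So we have to avoid the zeros of only finitely many of the functions in \Lm{lm:foci}(c). Move the
tangency to a point $t_1\in\Sigma$, arbitrarily close to $t_0$, where none of them vanishes. Then
$\mathbb G(t)$ is $\epsilon$-dense for all $t$ near $t_1$. From now on we restrict the parameter to
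$t_1+\Pi$.

\emph{A cycle of tangencies.} We create tangencies between $W^u(P_i)$ and $W^s(P_{i+1})$ one at a
time, staying in $\Sigma$. Throughout we keep one auxiliary tangency, which at first is that of $O$.
Suppose that those with splitting functions $\mu_1,\dots,\mu_{i-1}$ have been created, where $i<N'$.
Suppose also that their differentials, together with that of the auxiliary splitting function, span
a space close to the span of $\dd\mu,\dd\chi_1,\dots,\dd\chi_{i-1}$.

By \Lm{lm:sheets}, there is a splitting function $\tilde\mu$ for $W^u(Q_i)$ and $W^s(P_{i+1})$ that is
arbitrarily $C^1$-close to the auxiliary one. By \Eq{eq:basis}, a small move within $\Sigma$ makes
$\tilde\mu$ vanish while keeping $\mu_1=\dots=\mu_{i-1}=0$. This is the new auxiliary tangency. Apply
\Lm{lm:sheets} to it, omitting the last term. We obtain a splitting function for $W^u(P_i)$ and
$W^s(P_{i+1})$ of the form
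\[
  \mu_i=\tilde\mu+\lambda^m\big[C\cos(m\chi_i+\vartheta)+o(1)\big].
\]
On the submanifold of $\Sigma$ where $\tilde\mu,\mu_1,\dots,\mu_{i-1}$ vanish we have $\dd\chi_i\ne0$. So
the bracket has a zero on it within distance $\cO(1/m)$. At this zero the direction of
$\dd(\mu_i-\tilde\mu)$ tends to that of $\pm\dd\chi_i$ as $m\to\infty$. This completes the inductive step.

After $N'-1$ steps, use \Lm{lm:sheets} once more to replace the auxiliary tangency by one between
$W^u(P_{N'})$ and $W^s(P_1)$. We arrive at a point $t_*\in\Sigma$, arbitrarily close to $t_1$, with a cycle
of $N'$ tangencies. By \Eq{eq:basis}, the $\mu_n$ and $\vphi_n$ are coordinates there, and $\dd B\ne0$ on
the manifold $S=\{\mu_1=\dots=\mu_{N'}=0\}$. The tangent space of $S$ is arbitrarily close to the common
kernel in $\Pi$ of $\dd\mu$ and the $\dd\chi_i$.

\emph{Density of the coefficients.} Let $\theta_n$ be either of the two angles modulo $2\pi$ for which
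$c_n^0R_{\theta_n}b_{n-1}^0=0$ at $t_*$. Take any $(x_n,w_n)\in(0,\theta_n)+\mathbb G(t_*)$, and integers $k_n$
that realize it in the limit $K\to\infty$. The equations \Eq{eq:match} have solutions $\hat t\in S$ with
\[
  \vphi_n(\hat t)=\vphi_n(t_*)+\frac{w_n+o(1)}{k_n}.
\]
Since $k_n/K\to1/\log\gamma_n$, we have $K(\hat t-t_*)\to\mathbf v$, where
$\mathbf v=\sum w_n\log\gamma_n\,\partial/\partial\vphi_n$ is tangent to $S$. Hence
\[
  \log\Gamma_n-K\to x_n+\frac{\dd\log\gamma_n(\mathbf v)}{\log\gamma_n},\qquad
  j_n=\frac{p_{P_n}}{\log\gamma_n}\,\dd B(\mathbf v).
\]
\Lm{lm:resc1} applies, and \Eq{eq:beta} expresses $(\log|\beta_n|)\in\R^{N'}$ as an affine function of
$(x,w)$.

This function is onto. The cyclic operator acting on $\sigma$ in \Eq{eq:beta} has symbol
\[
  2\zeta^{-2}+\tfrac12\zeta^{-1}-\tfrac52=-\frac{(\zeta-1)(5\zeta+4)}{2\zeta^2},
\]
whose only zero on the unit circle is $\zeta=1$. So varying $x$ produces all increments with zero sum. The
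sum itself equals $\sum j_n$ plus a constant, and it varies with $w$ because $\dd B\ne0$ on $S$.

The linear part of this function has norm at most a constant $C_0$ that is independent of $\epsilon$. This
is because $t_*$ and the tangent space of $S$ are close to data fixed at $t_0$. The attained vectors
$(\log|\beta_n|)$ are therefore $C_0\epsilon$-dense in $\R^{N'}$. The product of the $\beta_n$ is positive,
since $f_t$ preserves orientation. The choices of the $\theta_n$ give every sign pattern with positive
product, and the $M_n$, $\alpha_n$ are arbitrary. Letting $\epsilon\to0$, we obtain all of $\cH_{N'}$. \qed

\section{Maps with constant Jacobian: Proof of Theorems \ref{tm:1} and \ref{tm:2}}\label{sec:density}

By \Eq{eq:idem}, the type $(1,2)$ case of \Th{tm:1} follows from the type $(2,1)$ case applied to
$g_\eps^{-1}$ and $H^{-1}$. So let $\cR$ denote either $\cR(\cQ)$ or $\cR(\{g_\eps:|\eps|<\eps_0\})$ with
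$\lambda<1$. By \Th{tm:gain} and \Eq{eq:idem}, $\cR$ contains $\cH_N$ for all $N\ge2$.

Let $\cS$ be the set of finite compositions of maps
\[
  (x,y,z)\mapsto(y,\ z,\ M+\beta x+\alpha y+lz+qz^2),\qquad \beta\ne0 .
\]
It contains the cyclic permutation of the coordinates, whose cube is the identity. So every element can be
written with at least two factors. If all the coefficients $q$ are nonzero, a periodic affine change of the
$z_n$ reduces the composition to the form \Eq{eq:HN}. Since $\cR$ is closed, it contains every
orientation-preserving element of $\cS$.

The set $\cS$ also contains the maps that replace $x$ by $M+\beta x+\alpha y+lz+qz^2$ and fix $y,z$, together
with their conjugates under the cyclic permutation. Hence $\cS$ is a group, and it contains all invertible
affine maps.

Consider the polynomials $f(y,z)$ for which all the shears $x\mapsto x+Cf(y,z)$, $C\in\R$, belong to $\cS$. They
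form a vector space that contains the affine functions. By conjugation, this space is invariant under affine
changes of $(y,z)$ and under $y\mapsto y+z^2$. If it contains all polynomials of degree $j\ge1$, then it contains
$(y+z^2)z^{j-1}-yz^{j-1}=z^{j+1}$. It then contains the $(j+1)$st powers of all linear forms, and so all
polynomials of degree $j+1$. Thus $\cS$ contains all maps
\begin{equation}\label{eq:HL}
  (x,y,z)\mapsto(y,\ z,\ x+f(y,z)),\qquad f\ \text{a polynomial}.
\end{equation}

Turaev proved that every volume- and orientation-preserving $C^r$ diffeomorphism of $\R^3$ is a limit, in $C^r$
on compact sets, of compositions of maps \Eq{eq:HL} (Lemma 2 in the arXiv version of \cite{T15}). A
diffeomorphism $H$ with constant positive Jacobian is such a diffeomorphism followed by a dilation. Hence
$H\in\cR$. Finally, for fixed $n$ and $h$ the inequality in \Th{tm:1} is an open condition on the parameters. This
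proves both theorems. \qed

\subsection*{Remarks}

\begin{enumerate}
\item The theorems also apply when $H$ is only a smooth embedding of a closed ball with constant positive
Jacobian. After a dilation we may assume that $H$ preserves volume. The isotopy $(H(sx)-H(0))/s$, combined with
affine ones, joins it to the identity through volume-preserving embeddings. The velocity field is a curl.
Extending its vector potential with compact support extends $H$ to $\R^3$.

\item The hypothesis on the Jacobian of $H$ cannot be dropped. Suppose that each map in $\cG$ has constant
Jacobian. Then any $H\in\cR(\cG)$ has the same Jacobian at all of its hyperbolic fixed points, since these points
persist under approximation. This applies to $\cQ$, and the construction in \Sec{sec:foci} shows that $\cQ$
contains three-parameter subfamilies satisfying (A)--(D).
\end{enumerate}

\section{Conclusions}

The 3D H\'enon map describes the single-round orbits of the bifurcation studied in \cite{GMO}. We have seen that
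no finite-parameter normal form describes the multi-round ones. The three parameters $(\mu,\vphi,J)$ already
suffice to reproduce, to any accuracy, all orientation-preserving three-dimensional dynamics with constant
Jacobian. Several questions are not settled by our argument.
\begin{enumerate}
\item Does \Th{tm:2} hold with $M_3=0$, that is, for the map \Eq{eq:H} itself?

By \Th{tm:1}, it would be enough to find one tangency satisfying (A)--(D) in that family. The construction in
\Sec{sec:foci} needs either $M_3\ne0$ or at least two factors.

\item Is there a volume-preserving version with the two parameters $(\mu,\vphi)$?

Our first steps use small variations of the Jacobian in an essential way.

\item If the Jacobian of $g_\eps$ is not constant, which additional condition gives approximation of all
orientation-preserving diffeomorphisms?

The rescalings used here lose all information about the variation of the Jacobian in phase space.
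\end{enumerate}

\end{document}
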